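# Instance-Optimal Two-Sample Testing with Data-Thinned Adaptive Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** The difficulty of testing whether two discrete distributions are equal depends strongly on their shape. When one of them is known, this dependence is understood up to constant factors. When both are unknown, the available instance-by-instance results lose logarithmic factors. We remove these losses, for every distribution and for samples of equal or unequal size. We construct a single test, valid under every null hypothesis, and compare it with an oracle that knows one distribution exactly up to a relabeling of the categories. For every $\gamma>0$, our test detects all alternatives at $1+\gamma$ times the oracle's detection radius, using samples that are larger by a factor depending only on $\gamma$. The test uses collision statistics whose weights and truncation level are learned from thinned copies of the data. We also characterize the optimal radius. It is the sum of the radius for a known distribution and an explicit term that measures how well frequent categories mask rare ones.

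## 1 Introduction

Comparing two vectors of counts is a basic task in statistics. We observe $n$ independent draws from a distribution $p$ and $m\ge n$ independent draws from a distribution $q$, both on $[k]=\{1,\dots,k\}$. We must decide whether $p=q$ or whether the total variation distance $d(p,q)=\sum_i(q_i-p_i)_+$ is at least $\varepsilon$. This problem is also called closeness testing (Batu et al., 2013). Its worst-case sample complexity is known for equal sample sizes (Chan et al., 2014) and for unequal ones (Bhattacharya and Valiant, 2015; Diakonikolas and Kane, 2016). Worst-case bounds grow polynomially with $k$, however, and say little about data such as word frequencies, where a huge alphabet carries a rapidly decaying distribution.

Two lines of work go beyond the worst case. The first seeks the optimal rate for each $q$. When $q$ is known, Valiant and Valiant (2017) found this rate up to constant factors in the sample size and in $\varepsilon$; see also Balakrishnan and Wasserman (2019). When $q$ is unknown, Diakonikolas and Kane (2016) gave a test whose sample size adapts to $q$, with polylogarithmic overhead. The closest earlier result is due to Lam-Weil, Carpentier and Sriperumbudur (2022). They determined a local minimax rate up to logarithmic factors, for equal sample sizes, over a class of distributions whose level sets resemble those of a given vector. The second line competes with an oracle that knows the pair $(p,q)$ up to a common relabeling. Against that oracle a polynomial loss is unavoidable (Acharya et al., 2012).

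These results leave open whether the theorem of Valiant and Valiant has a two-sample counterpart. Is there one test that is optimal up to constants for every unknown $q$? We show that there is. Our contributions are the following.

- We construct a thinned weighted collision test (TWC) that needs no knowledge of $q$, $k$ or $\varepsilon$. With a constant factor more data, it comes within a factor $1+\gamma$ of the detection radius of an oracle that knows the exact multiset of values of $q$.
- We characterize that radius for every $q$ and all $m\ge n$, without logarithmic factors.
- We prove the matching lower bound on the set of relabelings of a single distribution, with no enlargement of this set.

Section 2 describes the test and Section 3 states its guarantees. Section 4 evaluates the rate in two examples, and Section 5 discusses what remains open. The main proofs are in the Supplementary Materials that follow.

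## 2 The TWC Method

### 2.1 Weighted Collision Statistics

For count vectors $X,Y$ and weights $v_i\in[0,1]$, let $S_i=X_i+Y_i$ and
$$
T=\sum_i v_i\{(X_i-Y_i)^2-S_i\},\qquad V=2\sum_i v_i^2S_i(S_i-1). \tag{1}
$$
We say that the statistic *fires* if $T>3\sqrt V$. The summands of $T$ are those of Chan et al. (2014). For independent Poisson counts they estimate the squared differences of the means without bias. Good weights depend on the unknown $q$, so they have to be estimated.

### 2.2 Constructing the Weights

Fix integers $m\ge n\ge1$ and $D\ge1$. We take $\mathrm{Poi}(Dn)$ observations from $p$ and $\mathrm{Poi}(Dn+100m+n)$ observations from $q$. We assign each observation from $q$ independently to one of three folds, with probabilities proportional to $Dn$, $100m$ and $n$. This is Poisson thinning; see Neufeld et al. (2024) for a general account. It yields independent counts
$$
X_i\sim\mathrm{Poi}(Dnp_i),\quad Y_i\sim\mathrm{Poi}(Dnq_i),\quad Z_i\sim\mathrm{Poi}(100mq_i),\quad W_i\sim\mathrm{Poi}(nq_i).
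$$

Let $\hat\jmath$ be an index that maximizes $Z_i$, and let $K=10^4$. For $\tau\in(0,\infty]$ define
$$
v_i^{(1)}(\tau)=\min\Big\{1,\Big(\frac{\tau m}{Z_i+1}\Big)^{2/3}\Big\}\mathbf 1\{i\ne\hat\jmath\},
\qquad v_i^{(2)}=\mathbf 1\{Z_i\le K\}. \tag{2}
$$
The first weights target frequent categories and the second target rare ones. The exponent $2/3$ and the separate treatment of the largest category come from Valiant and Valiant (2017). An independent sample is also used for normalization by Diakonikolas and Kane (2016) and Lam-Weil et al. (2022).

### 2.3 Selecting the Truncation Level

A union bound over values of $\tau$ would cost more than a constant factor. We instead select one value from the last fold:
$$
\widehat\Sigma(\tau)=\sum_i v_i^{(1)}(\tau)^2W_i(W_i-1),\qquad
\hat\tau=\sup\{\tau:\widehat\Sigma(\tau)\le100\}. \tag{3}
$$
The function $\widehat\Sigma$ is nondecreasing and piecewise affine in $\tau^{4/3}$, so $\hat\tau$ can be found by sorting.

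**Algorithm 1: $\mathrm{TWC}(n,m,D)$.** The input is $100(D+101)n$ observations from $p$ and $100(D+101)m$ observations from $q$.

1. Draw the two Poisson sample sizes. Accept if either exceeds the available number of observations.
2. Form $X,Y,Z,W$ and compute $\hat\jmath$ and $\hat\tau$.
3. Compute (1) three times: with weights $v^{(1)}(\hat\tau)$, with weights $v^{(2)}$, and with weight one on the single pooled pair $(\sum_{i\ne\hat\jmath}X_i,\sum_{i\ne\hat\jmath}Y_i)$.
4. Reject if at least one of the three statistics fires.

## 3 Properties of the TWC Test

We begin with the oracle. Let $k\ge2$, let $\pi_1\ge\dots\ge\pi_k\ge0$ be a probability vector, and let $[\pi]$ be the set of its permutations. The *oracle radius* $\varepsilon^*_{n,m}(\pi)$ is the infimum of all $\varepsilon>0$ for which some test, using $n$ observations from $p$ and $m$ from $q$, has both of the following properties.

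- It rejects with probability at most $1/3$ whenever $p=q\in[\pi]$.
- It rejects with probability at least $2/3$ whenever $q\in[\pi]$ and $d(p,q)\ge\varepsilon$.

The oracle's test may be randomized and may depend on $\pi$ and $\varepsilon$. It need not be valid outside $[\pi]$.

To describe the radius, call $i$ *light* if $\pi_i\le1/m$, and let $L$ be the set of light indices. Put
$$
\nu_i=(n\pi_i)^2e^{-m\pi_i},\qquad N=\sum_i\nu_i .
$$
With the convention $0/0=0$, define
$$
r^{\rm id}=\frac1n+\max\Big\{\sum_{i\ge2}\delta_i:\ 0\le\delta_i\le\pi_i,\ \ \sum_{i\ge2}\Big(\frac{n\delta_i^2}{\pi_i}\Big)^2\le1\Big\}, \tag{4}
$$
$$
r^{\rm mask}=\max\Big\{\sum_{i\in L}\delta_i:\ 0\le\delta_i\le\pi_i,\ \ n^2\sum_{i\in L}\delta_i^2\le\sqrt N\Big\}, \tag{5}
$$
and set $\rho_{n,m}(\pi)=r^{\rm id}+r^{\rm mask}$. The first term is a variational form of the Valiant–Valiant radius for known $q$. In the second, $\sqrt N$ is roughly the noise in the number of collisions among categories that the sample from $q$ cannot tell apart from light ones.

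The factor $1+\gamma$ requires one more quantity. Let $a_{n,m}(\pi)$ be the largest mass of a set $A=\{i:\pi_i\le\theta\}$, $\theta\ge0$, such that
$$
\sum_{i\in A}(n\pi_i)^2\le1,\qquad\text{or}\qquad A\subseteq L\ \text{ and }\ \sum_{i\in A}(n\pi_i)^2\le\sqrt N. \tag{6}
$$
Taking $\delta=\pi\mathbf 1_A$ in (4) or (5) shows that $a_{n,m}\le\rho_{n,m}$. In the first case we use that $\pi_1\le1/n$ if $1\in A$.

The following lemma limits what the oracle can detect.

**Lemma 1.** *Let $0<\beta\le1/20$ and let $B\ge10^6/\beta^2$ be an integer. For every $\pi$ and all $m\ge n\ge1$,*
$$
\varepsilon^*_{n,m}(\pi)\ge\max\Big\{(1-10\beta)\,a_{Bn,Bm}(\pi),\ \frac{\rho_{Bn,Bm}(\pi)}{700}\Big\}.
$$

Thus almost the whole tail mass $a$ can be rearranged without detection. The next result shows that TWC detects any discrepancy that is slightly larger.

**Proposition 1.** *There is a universal constant $C_1$ with the following property. Let $0<\eta\le1$ and $D\ge C_1/\eta^2$. Then $\mathrm{TWC}(n,m,D)$ rejects with probability at most $3/10$ whenever $p=q$. It rejects with probability at least $2/3$ whenever $q\in[\pi]$ and*
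$$
d(p,q)\ge a_{n,m}(\pi)+\eta\,\rho_{n,m}(\pi).
$$

Together they give our main result.

**Theorem 1.** *For every $\gamma\in(0,1)$ there is a constant $C_\gamma=O(\gamma^{-4})$ with the following property. For all $m\ge n\ge1$ there is a test, depending only on $n,m,\gamma$ and using at most $C_\gamma n$ observations from $p$ and $C_\gamma m$ from $q$, such that for every $k\ge 2$:*

*(a) it rejects with probability at most $1/3$ whenever $p=q$;*

*(b) for every $\pi$, it rejects with probability at least $2/3$ whenever $q\in[\pi]$ and $d(p,q)\ge(1+\gamma)\,\varepsilon^*_{n,m}(\pi)$.*

*Proof.* Take $\beta=\gamma/40$, $B=\lceil10^6/\beta^2\rceil$, $\eta=\gamma/1400$ and $D=\lceil C_1/\eta^2\rceil$. Lemma 1 gives
$$
a_{Bn,Bm}+\eta\rho_{Bn,Bm}\le\Big(\frac1{1-\gamma/4}+\frac\gamma2\Big)\varepsilon^*_{n,m}\le(1+\gamma)\varepsilon^*_{n,m}.
$$
Apply Proposition 1 to $\mathrm{TWC}(Bn,Bm,D)$, with $C_\gamma=100(D+101)B$. ∎

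Theorem 1 says that exact knowledge of the values of $q$, without their labels, saves at most a constant factor in sample size, apart from the slack $1+\gamma$ in the distance. The same two results identify the radius.

**Theorem 2.** *There is a universal integer $C$ such that, for every $\pi$ and all $m\ge n\ge1$,*
$$
\varepsilon^*_{n,m}(\pi)\ge\frac{\rho_{Cn,Cm}(\pi)}{700}
\qquad\text{and}\qquad
\varepsilon^*_{Cn,Cm}(\pi)\le2\rho_{n,m}(\pi).
$$

*Proof.* Use Lemma 1 with $\beta=1/20$, Proposition 1 with $\eta=1$, and $a_{n,m}\le\rho_{n,m}$. ∎

The entire cost of not knowing $q$ is therefore the term $r^{\rm mask}$. It vanishes once $1/m$ is below the smallest positive entry of $\pi$.

## 4 Application to Finite Alphabets and Power Laws

Hölder's inequality gives $r^{\rm id}\le1/n+k^{1/4}n^{-1/2}$. Since $N\le n^2/m$, the Cauchy–Schwarz inequality gives $r^{\rm mask}\le k^{1/2}n^{-1/2}m^{-1/4}$. Hence TWC detects distance $\varepsilon$ when
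$$
n\gtrsim\max\Big\{\frac{\sqrt k}{\varepsilon^2},\ \frac{k}{\sqrt m\,\varepsilon^2}\Big\},
$$
which is the known optimal worst-case bound.

Next let $\pi_i\propto i^{-s}$ with $s>1$ fixed, let $m=n$, and let $k$ be sufficiently large relative to $n$. The maximizers in (4) and (5) have the forms $\min\{\pi_i,\tau^{1/3}\pi_i^{2/3}\}$ and $\min\{\pi_i,\tau\}$, respectively. For $s\ne3/2$ the first gives
$$
r^{\rm id}\asymp n^{-\min\left\{\frac12,\ \frac{2(s-1)}{2s-1}\right\}},
$$
with an extra logarithmic factor at $s=3/2$. For the second we have $N\asymp n^{1/s}$, $n^2\tau^{2-1/s}\asymp\sqrt N$ and $r^{\rm mask}\asymp\tau^{1-1/s}$. Theorem 2 yields, for every $s>1$,
$$
\varepsilon^*_{n,n}(\pi)\asymp n^{-\min\left\{\frac12,\ \frac{(s-1)(4s-1)}{2s(2s-1)}\right\}}.
$$
The parametric rate holds for $s>3/2$ when $q$ is known, but only for $s\ge1+1/\sqrt2$ in the two-sample problem. TWC attains the two-sample rate without knowing $s$.

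## 5 Discussion

We have shown that one two-sample test is optimal for every discrete distribution, up to a constant factor in the sample sizes and a factor $1+\gamma$ in the distance. Estimating the weights and the truncation level causes no logarithmic loss, because the analysis needs accurate weights only on a constant fraction of the discrepancy.

Our constants are large and we have not tried to optimize them. We do not know whether $\gamma=0$ is possible in Theorem 1. We have also fixed the error probability. Majority voting reduces it to $\alpha$ at the cost of a factor $O(\log(1/\alpha))$ in sample size, but the optimal dependence on $\alpha$ for each $\pi$ is left for future work.

## Supplementary Materials

### S1 Proof of Proposition 1

**Level.** Suppose $p=q$. Given $Z$, $W$ and the totals $S_i$, the differences $X_i-Y_i$ are independent, and each is a sum of $S_i$ random signs. Hence $T$ has conditional mean zero and conditional variance $V$. The same holds for the pooled pair. By Cantelli's inequality each statistic fires with probability at most $1/10$. Step 1 can only reduce the rejection probability, so the level is at most $3/10$.

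For the power we use the following moment bound.

**Lemma 2.** *There is a universal constant $C_2$ with the following property. Let $X_i\sim\mathrm{Poi}(x_i)$ and $Y_i\sim\mathrm{Poi}(y_i)$ be independent, and let $v_i\in[0,1]$ be fixed. Put*
$$
\Delta=\sum_iv_i(x_i-y_i)^2,\qquad\sigma^2=\sum_iv_i^2y_i^2 .
$$
*If $\Delta\ge C_2\max\{\sigma,1\}$, then the statistic (1) fires with probability at least $0.95$.*

*Proof.* Let $\Gamma^2=\sum_iv_i^2(x_i+y_i)^2$. Then $\Gamma^2\le8\sigma^2+2\Delta\le\zeta^2\Delta^2$, where $\zeta^2=8/C_2^2+2/C_2$. The Poisson moment formulas give $\mathbb ET=\Delta$, $\mathbb EV=2\Gamma^2$ and
$$
\operatorname{Var}T=\sum_iv_i^2\{2(x_i+y_i)^2+4(x_i+y_i)(x_i-y_i)^2\}\le2\Gamma^2+4\Gamma\Delta .
$$
Thus $\mathbb P(T\le\Delta/2)\le8\zeta^2+16\zeta$ and $\mathbb P(3\sqrt V\ge\Delta/2)\le72\zeta^2$. Take $C_2$ large. ∎

Relabel so that $q=\pi$, and write $\rho=\rho_{n,m}(\pi)$ and $a=a_{n,m}(\pi)$. Step 1 of the algorithm stops with probability at most $0.02$, by Markov's inequality. We may therefore analyze the untruncated Poisson counts and subtract $0.02$ at the end.

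**Step 1: two bounds on $\rho$.** First,
$$
n\rho\ge1\qquad\text{and}\qquad n\rho^2\ge1-\pi_1. \tag{7}
$$
The second inequality follows from the first if $n(1-\pi_1)\le1$. Otherwise use $\delta_i=\pi_i/\sqrt{n(1-\pi_1)}$ in (4).

Second, let $M=\max\{\sqrt N,1\}$. Then
$$
0\le\delta_i\le\pi_i\ \text{ and }\ n^2\sum_{i\in L}\delta_i^2\le M\quad\Longrightarrow\quad\sum_{i\in L}\delta_i\le\rho. \tag{8}
$$
For $N\ge1$ this is (5). For $N<1$, the vector $\delta\mathbf 1_L$ satisfies the constraint in (4), and its first entry is at most $1/n$.

**Step 2: deterministic weights.** Let $I=[k]$ if $\pi_1\le3/4$, and $I=[k]\setminus\{1\}$ otherwise. Put
$$
w_i=\min\Big\{1,\Big(\frac{\tau_1}{\max\{\pi_i,1/m\}}\Big)^{2/3}\Big\}.
$$
Here $\tau_1=\infty$ if $\sum_I(n\pi_i)^2\le1$. Otherwise $\tau_1$ is chosen so that $\sum_I(n\pi_iw_i)^2=1$. Let
$$
U_1=\{i\in I:\pi_i>\max\{\tau_1,1/m\}\}.
$$
We claim that for all real numbers $z_i$,
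$$
n^2\sum_{i\in U_1}w_iz_i^2\ge\frac1{9\rho^2}\Big(\sum_{i\in U_1}z_i\Big)^2. \tag{9}
$$

We may assume $\tau_1<\infty$. Let $b=\sum_I\pi_i\sqrt{w_i}$. The numbers $\pi_i\sqrt{w_i}$, $i\ge2$, satisfy the constraints in (4). If $1\in I$, then $\pi_1\sqrt{w_1}\le n^{-1/2}\le2\rho$ by (7). Hence $b\le3\rho$. Since $\pi_iw_i^{3/2}\le\tau_1$ for every $i$,
$$
1=\sum_I(n\pi_iw_i)^2\le n^2\tau_1b .
$$
On $U_1$ we have $1/w_i=\pi_i\sqrt{w_i}/\tau_1$. Therefore $\sum_{U_1}1/w_i\le b/\tau_1\le n^2b^2$, and Cauchy–Schwarz gives (9).

If $\tau_1\ge1/m$, put $U_2=\emptyset$ and $A=\{i\in I:\pi_i\le\tau_1\}$.

If $\tau_1<1/m$, define $\tau_2=1/m$ when $\sum_L(n\pi_i)^2\le M$, and otherwise choose $\tau_2<1/m$ with $n^2\sum_L\min\{\pi_i,\tau_2\}^2=M$. Then put
$$
U_2=\{i:\tau_2<\pi_i\le1/m\},\qquad A=\{i:\pi_i\le\tau_2\}.
$$

In both cases $A,U_1,U_2$ partition $I$. The set $A$ has the form $\{i:\pi_i\le\theta\}$ and satisfies (6), so its mass is at most $a$.

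If $U_2\ne\emptyset$, then (8) gives $\sum_L\min\{\pi_i,\tau_2\}\le\rho$. It follows that $|U_2|\tau_2\le\rho$ and $M\le n^2\tau_2\rho$. By Cauchy–Schwarz,
$$
n^2\sum_{i\in U_2}z_i^2\ge\frac M{\rho^2}\Big(\sum_{i\in U_2}z_i\Big)^2. \tag{10}
$$

**Step 3: estimated weights.** We record four facts.

(i) If $\pi_1>3/4$, then $\hat\jmath=1$ except with probability $0.01$. Indeed, the Chernoff bound for a difference of Poisson variables gives
$$
\mathbb P\Big(Z_1\le\sum_{i\ge2}Z_i\Big)\le\exp\{-(\sqrt{75m}-\sqrt{25m})^2\}<0.01.
$$

(ii) Call $i$ *good* if $Z_i\le K\max\{m\pi_i,1\}$. Each index fails to be good with probability at most $0.01$. So for any fixed nonnegative vector, the good indices carry at least half of its sum, except with probability $0.02$. A good index $i\ne\hat\jmath$ has $v_i^{(1)}(\tau_1)\ge(2K)^{-2/3}w_i$. A good light index has $v_i^{(2)}=1$.

(iii) We have $\mathbb P(Z_i\le K)\le e^K\mathbb Ee^{-Z_i}\le e^Ke^{-m\pi_i}$. Hence, except with probability $0.01$,
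$$
\sum_i(n\pi_iv_i^{(2)})^2\le100e^KN.
$$

(iv) Let $\Sigma(\tau)=\sum_i\{n\pi_iv_i^{(1)}(\tau)\}^2$. Outside the exceptional event in (i) and a further event of probability $0.02$,
$$
\hat\tau\ge\tau_1\qquad\text{and}\qquad\Sigma(\hat\tau)\le10^6 .
$$

To prove the first part of (iv), note that $\mathbb E(Z_i+1)^{-2}\le\min\{1,2/(100m\pi_i)^2\}$. Jensen's inequality then gives $\mathbb E\,v_i^{(1)}(\tau_1)^2\le w_i^2$. Outside the exceptional event in (i), only indices in $I$ contribute to $\widehat\Sigma(\tau_1)$. Their total contribution has expectation at most $\sum_I(n\pi_iw_i)^2\le1$, so it exceeds $100$ with probability at most $0.01$.

For the second part, condition on $Z$. There is nothing to prove if $\Sigma(\infty)\le10^6$. Otherwise choose $\tau^+$ with $\Sigma(\tau^+)=10^6$. For $W\sim\mathrm{Poi}(\lambda)$, the variable $W(W-1)$ has mean $\lambda^2$ and variance $4\lambda^3+2\lambda^2$. Thus $\widehat\Sigma(\tau^+)$ has mean $10^6$ and variance at most $4\cdot10^9+2\cdot10^6$. By Chebyshev's inequality it exceeds $100$ except with probability $0.01$, and then $\hat\tau\le\tau^+$.

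**Step 4: conclusion.** Let $\delta_i=(q_i-p_i)_+$ and $x=\eta\rho/3$. Since $\sum_i\delta_i\ge a+3x$ and $\sum_A\delta_i\le a$, at least one of the following holds:
$$
\sum_{U_1}\delta_i\ge x,\qquad\sum_{U_2}\delta_i\ge x,\qquad\text{or}\qquad\pi_1>3/4\ \text{ and }\ \delta_1\ge x.
$$
In the first two cases, apply (ii) to the restriction of $\delta$ to the relevant set. Fix $Z,W$ for which (i)–(iv) hold. Then one of the following three situations occurs.

*First, $\delta_{\hat\jmath}\ge x/4$.* By (7) and (i), $1-q_{\hat\jmath}\le4n\rho^2$. The pooled statistic therefore has
$$
\Delta\ge D^2n^2\eta^2\rho^2/144,\qquad\max\{\sigma,1\}\le4Dn^2\rho^2 .
$$

*Second, the good indices in $U_1\setminus\{\hat\jmath\}$ carry $\delta$-mass at least $x/4$.* The weights are nondecreasing in $\tau$. By (9), (ii) and (iv), the first statistic has
$$
\Delta\ge D^2(2K)^{-2/3}\eta^2/36^2,\qquad\max\{\sigma,1\}\le1000D .
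$$

*Third, the good indices in $U_2$ carry $\delta$-mass at least $x/2$.* By (10), (ii) and (iii), the second statistic has
$$
\Delta\ge D^2M\eta^2/36,\qquad\max\{\sigma,1\}\le10e^{K/2}DM .
$$

In each situation, $\Delta/\max\{\sigma,1\}\ge cD\eta^2$ for a universal $c>0$. With $C_1=C_2/c$, Lemma 2 applies conditionally on $Z,W$. All failure probabilities sum to at most $0.13<1/3$. ∎

### S2 Two Indistinguishable Perturbations

Fix $m\ge n$, $0<\beta\le1/2$ and $0<\kappa\le10^{-4}\beta^2$. Let $\xi_i$ be independent, equal to $-1$ with probability $1-\beta$ and to $(1-\beta)/\beta$ with probability $\beta$. Then
$$
\mathbb E\xi_i=0,\qquad\mathbb E\xi_i^2\le1/\beta,\qquad0\le1+\xi_i\le1/\beta .
$$
For a vector $0\le\delta\le\pi$, put $\tilde p_i=\pi_i+\delta_i\xi_i\ge0$ and
$$
\lambda_i=\kappa n\pi_i,\qquad\mu_i=\kappa m\pi_i,\qquad d_i=\kappa n\delta_i .
$$
Define two laws for a pair of counts,
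$$
P_i=\mathrm{Poi}(\lambda_i)\otimes\mathrm{Poi}(\mu_i),\qquad
Q_i=\mathbb E\,\mathrm{Poi}(\lambda_i+d_i\xi_i)\otimes\mathrm{Poi}(\mu_i).
$$
Let $\mathsf P$ and $\mathsf Q$ be obtained from $\bigotimes_iP_i$ and $\bigotimes_iQ_i$ by permuting the $k$ pairs uniformly at random.

**Lemma 3.** *We have $d(\mathsf P,\mathsf Q)\le0.01$ under either of the following conditions.*

*(I) $\sum_i(n\delta_i^2/\pi_i)^2\le3$.*

*(II) The vector $\delta$ is supported on a set $E\subseteq L$ and satisfies $n^2\sum_i\delta_i^2\le\sqrt N$. Moreover, there is a set $F$, disjoint from $E$, with $\sum_F\nu_j\ge N/3$ and $\pi_j\ge\pi_i$ for all $j\in F$, $i\in E$.*

Case (I) is the usual second-moment calculation. In case (II), the categories in $F$ mask those in $E$. Masking by heavier categories underlies the worst-case lower bounds of Batu et al. (2013) and Valiant (2011). To handle an arbitrary fixed $\pi$, we extract a common component from the masks, as in the blanket decomposition of Balle et al. (2019).

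*Proof under (I).* Let $t_i=d_i^2/\lambda_i$, so that $\sum_it_i^2\le3\kappa^2$. For an independent copy $\xi'$ we have $|t_i\xi_i\xi_i'|\le1$. Hence
$$
1+\chi^2\Big(\bigotimes_iQ_i\,\Big\|\,\bigotimes_iP_i\Big)=\prod_i\mathbb Ee^{t_i\xi_i\xi_i'}\le\prod_i(1+t_i^2/\beta^2)\le e^{3\kappa^2/\beta^2}.
$$
The claim follows from $d\le\frac12\sqrt{\chi^2}$, since a random permutation cannot increase the distance.

*Proof under (II).* We may assume $\delta\ne0$. Let $\bar\lambda=\max_E\lambda_i$ and $\bar\mu=\max_E\mu_i$. Both lie in $(0,\kappa]$. Define the probability law
$$
R=R_0\otimes\mathrm{Poi}(\bar\mu),\qquad R_0(x)=\frac{\bar\lambda^{(x-2)_+}}{c_0\,x!},\quad x=0,1,2,\dots,
$$
where the normalizing constant satisfies $1\le c_0\le e$. For a signed measure $H$, write $\|H\|_R^2=\sum_zH(z)^2/R(z)$.

*Each mask contains a multiple of $R$.* For $j\in F$ we have $\lambda_j\ge\bar\lambda$ and $\mu_j\ge\bar\mu$. Comparing mass functions gives
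$$
P_j\ge\min\{1,\lambda_j\}^2e^{-\lambda_j-\mu_j}R\ge\lambda_j^2e^{-3\lambda_j-\mu_j}R\ge\kappa^2\nu_jR. \tag{11}
$$

*Each perturbation is small relative to $R$.* Let $f_l$ be the $\mathrm{Poi}(l)$ mass function. If $0\le l\le\bar\lambda/\beta$, then $l^2/\bar\lambda\le1$. So for $r\in\{0,1,2\}$,
$$
\sum_x\frac{f_l(x-r)^2}{R_0(x)}\le e\sum_{y\ge0}\Big(\frac{l^2}{\bar\lambda}\Big)^y\frac{(y+1)(y+2)}{y!}\le7e^2 .
$$
Since $\partial_l^2f_l(x)=f_l(x-2)-2f_l(x-1)+f_l(x)$, we get $\|\partial_l^2f_l\|_{R_0}\le4e\sqrt7$. For $i\in E$ we also have
$$
\|\mathrm{Poi}(\mu_i)\|^2_{\mathrm{Poi}(\bar\mu)}=e^{(\mu_i-\bar\mu)^2/\bar\mu}\le e .
$$
Expand $f_{\lambda_i+d_i\xi_i}$ about $\lambda_i$ with a second-order integral remainder. The linear term has mean zero, and all intermediate parameters lie in $[0,\bar\lambda/\beta]$. Therefore
$$
\|Q_i-P_i\|_R\le\frac{d_i^2}{2\beta}\cdot4e\sqrt7\cdot\sqrt e\le\frac{24d_i^2}{\beta},\qquad i\in E. \tag{12}
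$$

*A coupling.* For $i\in E$, write the Jordan decomposition as $Q_i-P_i=s_i(R_i^+-R_i^-)$, where $s_i=d(P_i,Q_i)$ and $R_i^\pm$ are probability laws. Indices with $s_i=0$ can be omitted from $E$. Generate the pairs independently as follows.

- An index $j\in F$ is *special* with probability $\kappa^2\nu_j$. Its pair is then drawn from $R$, which is possible by (11).
- An index $i\in E$ is *special* with probability $s_i$. Its pair is then drawn from $R_i^-$ under $\mathsf P$ and from $R_i^+$ under $\mathsf Q$.
- Every other pair is drawn from its residual law, which is the same in both experiments.

Condition on the set of special indices and on all other pairs. These have the same law in both experiments. Let $\mathcal E\subseteq E$ be the set of special perturbed indices, and let $h$ be the number of special masks. Because of the final random permutation, it suffices to compare the two laws of the $h+|\mathcal E|$ special pairs in uniformly random order. We compare each with $R^{\otimes(h+|\mathcal E|)}$.

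*The shuffled pairs.* Fix a sign, and put
$$
g_i=\frac{dR_i^\pm}{dR}-1,\qquad G_\pm=\sum_{i\in\mathcal E}\|R_i^\pm\|_R .
$$
The likelihood ratio is $\Lambda(z)=\mathbb E_\phi\prod_{i\in\mathcal E}\{1+g_i(z_{\phi(i)})\}$, where $\phi$ is a uniform injection of $\mathcal E$ into the $h+|\mathcal E|$ positions. Each $g_i$ has mean zero under $R$. With an independent injection $\phi'$,
$$
\mathbb E_R\Lambda^2=\mathbb E_{\phi,\phi'}\prod_{(i,i'):\,\phi(i)=\phi'(i')}\big(1+\langle g_i,g_{i'}\rangle_{L^2(R)}\big).
$$

Suppose $h\ge1$, and expand the product over partial matchings between two copies of $\mathcal E$. A given matching of size $r\le|\mathcal E|$ is realized with probability
$$
\frac1{(h+|\mathcal E|)(h+|\mathcal E|-1)\cdots(h+|\mathcal E|-r+1)}\le h^{-r}.
$$
Moreover $|\langle g_i,g_{i'}\rangle|\le\|R_i^\pm\|_R\|R_{i'}^\pm\|_R$, so the matchings of size $r$ have total absolute weight at most $G_\pm^{2r}/r!$. Hence $\mathbb E_R\Lambda^2\le\exp(G_\pm^2/h)$. The distance to the product law is at most
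$$
\min\Big\{1,\tfrac12\sqrt{e^{G_\pm^2/h}-1}\Big\}\le G_\pm\sqrt{\frac2{h+1}} .
$$
The bound on the right also holds for $h=0$, because $G_\pm\ge1$ unless $\mathcal E$ is empty.

*Averaging.* The variables $G_\pm$ are independent of $h$. By (12),
$$
\mathbb EG_\pm=\sum_{i\in E}s_i\|R_i^\pm\|_R\le\sum_{i\in E}\|Q_i-P_i\|_R\le\frac{24\kappa^2\sqrt N}{\beta}.
$$
Also,
$$
\mathbb E\frac1{h+1}=\int_0^1\prod_{j\in F}(1-\kappa^2\nu_jt)\,dt\le\frac1{\kappa^2\sum_F\nu_j}\le\frac3{\kappa^2N}.
$$
The triangle inequality and Jensen's inequality now give $d(\mathsf P,\mathsf Q)\le48\sqrt6\,\kappa/\beta<0.01$. ∎

### S3 Proof of Lemma 1

Write $n_0,m_0$ for the oracle's sample sizes and $\varepsilon^*$ for its radius. Put $n=Bn_0$, $m=Bm_0$ and $\kappa=100/B$. All quantities in (4)–(6) now refer to $(n,m)$. Lemma 3 applies both with the given $\beta$ and with $\beta=1/2$.

**Step 1: reduction to Poisson counts.** When $\tilde p\ne0$, let $p=\tilde p/\sum_i\tilde p_i$. Suppose that $\delta$ satisfies (I) or (II). Suppose also that, with probability at least $0.9$, either $\tilde p=0$ or $d(p,\pi)\ge\varepsilon_0$. We claim that $\varepsilon^*\ge\varepsilon_0$.

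Otherwise there is an oracle test for radius $\varepsilon_0$. Given Poisson counts, accept if the first total is below $n_0$ or the second is below $m_0$. In all other cases, order each sample at random and apply the oracle test to the first $n_0$ and $m_0$ observations. Conditionally on $\xi$, the relabeling and the totals, these are independent draws from the normalized intensities.

Under $\mathsf P$, this procedure rejects with probability at most $1/3$. The totals have means $100n_0$ and $100m_0$, so by Chebyshev's inequality they are insufficient with probability at most $0.021$. By Lemma 3, they are insufficient with probability at most $0.031$ under $\mathsf Q$. This event includes the case $\tilde p=0$. Thus under $\mathsf Q$ the procedure rejects with probability at least
$$
\tfrac23(0.9-0.031)>\tfrac13+0.01,
$$
which contradicts Lemma 3.

**Step 2: the tail mass.** Let $A$ attain $a=a_{n,m}(\pi)$ and take $\delta=\pi\mathbf 1_A$. If $\sum_A(n\pi_i)^2\le3$, then (I) holds. Otherwise (6) forces $A\subseteq L$ and $N>9$. In that case (II) holds with $E=A$ and $F=[k]\setminus A$, because $\sum_F\nu_j\ge N-\sqrt N\ge N/3$.

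The vector $\tilde p$ vanishes on $\{i\in A:\xi_i=-1\}$. The remaining indices of $A$ have expected $\pi$-mass $\beta a$. By Markov's inequality, with probability at least $0.9$ the vector $\tilde p$ vanishes on a set of $\pi$-mass at least $(1-10\beta)a$. Step 1 gives $\varepsilon^*\ge(1-10\beta)a$.

**Step 3: general perturbations.** We show that
$$
\delta_1=0\ \text{ and }\ \delta\text{ satisfies (I) or (II)}\quad\Longrightarrow\quad\sum_i\delta_i\le160\,\varepsilon^*. \tag{13}
$$
Use $\beta=1/2$, so that the $\xi_i$ are uniform signs. Let $x=\sum_i\delta_i$ and $u=\sum_i\delta_i\xi_i$. Then $0<1+u\le2$, and
$$
4d(p,\pi)\ge2(1+u)\,d(p,\pi)=\sum_i|\delta_i\xi_i-u\pi_i| .
$$
The terms with indices $1$ and $i$ sum to at least $\delta_i$, because $\delta_1=0$ and $\pi_1\ge\pi_i$. The terms with $u\xi_i\le0$ sum to at least $(x-|u|)/2$. Hence
$$
4d(p,\pi)\ge\max\Big\{\max_i\delta_i,\ \frac{x-|u|}2\Big\}.
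$$
If $\max_i\delta_i\ge x/40$, this gives $d(p,\pi)\ge x/160$. Otherwise $\mathbb Eu^2\le x^2/40$, so $|u|\le x/2$ with probability at least $0.9$, and then $d(p,\pi)\ge x/16$. Step 1 proves (13).

**Step 4: the term $r^{\rm id}$.** By (13), the maximum in (4) is at most $160\varepsilon^*$. For the term $1/n$, mix $\pi$ with the point mass at $k$, giving the point mass weight $1/(4n_0)$. The mixture is at distance at least $1/(8n_0)$ from $\pi$. The laws of $n_0$ observations from the two distributions are at distance at most $1/4<1/3$. Hence $\varepsilon^*\ge1/(8n_0)\ge1/n$, and
$$
r^{\rm id}\le161\,\varepsilon^* .
$$

**Step 5: the term $r^{\rm mask}$.** Let $\delta$, supported on $L$, attain (5). If $N<9$, then $\delta/\sqrt3$ satisfies the constraints in (4), and its first entry is at most $1/n$. So $r^{\rm mask}\le\sqrt3\,r^{\rm id}\le480\varepsilon^*$.

Suppose $N\ge9$. Let $J$ be the smallest index with $\sum_{j\le J}\nu_j\ge N/3$, and put $F=\{1,\dots,J\}$. Then $\pi_J>0$. Every $\nu_j$ is at most $1$ because $n\le m$, so
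$$
\sum_{j\le J}\nu_j\le N/2\le\sum_{j>J}\nu_j .
$$
The restriction of $\delta$ to $\{i>J\}$ satisfies (II). By (13), its sum is at most $160\varepsilon^*$.

It remains to bound $\sum_{j\le J}\delta_j$. We may assume that $F$ contains a light index, and then every $i>J$ is light. Each light $j\le J$ has $\nu_j\ge(n\pi_J)^2/e$, so there are at most $eN/(2n^2\pi_J^2)$ such indices. Cauchy–Schwarz gives
$$
\sum_{j\le J}\delta_j\le\sqrt{\frac e2}\;\frac{N^{3/4}}{n^2\pi_J}.
$$
Now let $S=\sum_{i>J}(n\pi_i)^2\ge N/2\ge\sqrt N$, and define
$$
\delta_i'=\pi_iN^{1/4}S^{-1/2}\,\mathbf 1\{i>J\}.
$$
This vector satisfies $0\le\delta'\le\pi$ and (II). Since $\sum_{i>J}\pi_i\ge S/(n^2\pi_J)$,
$$
\sum_i\delta_i'\ge\frac{N^{1/4}\sqrt S}{n^2\pi_J}\ge\frac{N^{3/4}}{\sqrt2\,n^2\pi_J}.
$$
Thus $\sum_{j\le J}\delta_j\le\sqrt e\sum_i\delta_i'\le320\varepsilon^*$ by (13). Again $r^{\rm mask}\le480\varepsilon^*$.

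Together with Step 4, this gives $\rho_{n,m}(\pi)\le641\varepsilon^*$, which completes the proof. ∎
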